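# Hydrodynamic Limit for the Matrix Ablowitz-Ladik Discretization of the Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract**: The defocusing Ablowitz-Ladik lattice has an integrable version in which the wave field is a $q\times p$ matrix. For every $p,q$ we prove that this lattice, started from a local Gibbs state, has an Euler scale limit at all macroscopic times. No smallness condition is imposed. The hydrodynamic fields are the $p+q$ local Lyapunov exponents, as functions of a complex spectral parameter. They are determined by the unique solution of $p+q-1$ elliptic equations coupled through the Cartan matrix. For $p=q=1$ these are the equations proposed by Spohn, which are thereby derived from the microscopic dynamics.

## 1 Introduction

For a $q\times p$ matrix $\psi(x,t)$, the defocusing nonlinear Schrödinger equation reads
$$\mathrm i\partial_t\psi=-\partial_x^2\psi+2\psi\psi^*\psi. \tag{1.1}$$
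It includes the scalar equation and, for $p=1$, $q=2$, the Manakov system. Its Ablowitz-Ladik (AL) discretization is [1]
$$\begin{aligned}\dot\alpha_j&=\mathrm i\big(\alpha_{j+1}(1-\beta_j\alpha_j)+(1-\alpha_j\beta_j)\alpha_{j-1}\big),\\ \dot\beta_j&=-\mathrm i\big(\beta_{j+1}(1-\alpha_j\beta_j)+(1-\beta_j\alpha_j)\beta_{j-1}\big).\end{aligned}\tag{1.2}$$
For scalars the defocusing case is $\beta_j=\bar\alpha_j$. For matrices the Hermitian reduction needs more care [2, 3], and we use a gauge in which the variables lie in the group $U(p,q)$.

For the scalar lattice, Spohn [4] obtained the Euler equations of generalized hydrodynamics [5, 6]. His formula for the density of states in a generalized Gibbs ensemble (GGE) was proved in [7, 8], and he completed the computation of the average currents in [9]. These results concern stationary states. The Euler equations themselves rest on the assumption that local GGEs are propagated by the dynamics.

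Hydrodynamic limits without such an assumption are known for hard rods [10] and the box-ball system [11]. The closest earlier result is the recent theorem of Aggarwal and Nicoletti [12] for the Toda lattice, with independent initial variables and sufficiently small density. They follow the localized eigenvectors of the Lax matrix and obtain error bounds for quasiparticle trajectories.

We prove the hydrodynamic limit of the defocusing AL lattice for all $p,q$, for dependent initial data, and without a small parameter. The precise statement is Theorem 3. Section 8 recovers the equations of [4].

The matrix case is structurally different from Toda and scalar AL. Those have $2\times2$ transfer matrices, hence a single Lyapunov exponent, which the Thouless formula ties to the density of states. Here the transfer matrices have size $n=p+q$, and each of the $n-1$ partial sums of Lyapunov exponents has its own density of states in the complex plane. There are thus $n-1$ species of quasiparticles. The main task is to show that they do not form bound states, which we do by estimating a discriminant.

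Several ingredients are borrowed. The integrated form of the hydrodynamic equations follows [13, 14], and logarithmic potentials have been used in this context since Lax and Levermore [15]. Subharmonicity of Lyapunov exponents goes back to [16]. Locating quasiparticles by localization centers is due to Aggarwal [17], and we find these centers by the avalanche principle of [18]. Transferring superexponential estimates from an invariant measure is the idea of [19]. Smoothing by convolution on a group is taken from [20, 21].

## 2 The periodic matrix AL system

*Equations of motion.* Let $J=\mathrm{diag}(1_p,-1_q)$ and $G=U(p,q)=\{g: g^*Jg=J\}$. For $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in G$ set
$$l=a^{-1}b=(d^{-1}c)^*,\qquad r=ca^{-1}=(bd^{-1})^*.$$
Then $\|l\|,\|r\|<1$ and $\|g\|=\|g^{-1}\|\le2|\det a|=2|\det d|$. On a ring, $g_{j+N}=g_j$, the evolution in the microscopic time $s$ is
$$\dot g_j=-\mathrm i\begin{pmatrix}0&l_{j+1}\\-l_{j+1}^*&0\end{pmatrix}g_j+\mathrm i\,g_j\begin{pmatrix}0&-r_{j-1}^*\\r_{j-1}&0\end{pmatrix}.\tag{2.1}$$
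Appendix A shows that this is (1.2) in another gauge.

Both multipliers in (2.1) are bounded, lie in $\mathfrak u(p,q)$, and do not depend on $g_j$. Hence the flow is global and preserves Haar measure on $G^N$. Since $\partial_s\log\det a_j=-\mathrm i\,\mathrm{tr}(l_{j+1}r_j-l_jr_{j-1})$, the log intensity $\sum_j\log|\det a_j|^2$ is conserved. Therefore $\lambda_P^{\otimes N}$ is invariant, where
$$\lambda_P(\mathrm dg)=Z^{-1}|\det a|^{-2(P+n-1)}\mathrm dg,\qquad P>0.$$
Under $\lambda_P$ the matrix $l$ has density proportional to $\det(1-l^*l)^{P-1}$, and $\log\|g\|$ has an exponential moment.

*Transfer matrices.* For $z\in\mathbb C^*=\mathbb C\setminus\{0\}$ let $D=\mathrm{diag}(z1_p,1_q)$. Equation (2.1) is the compatibility condition for
$$\psi_{j+1}=g_jD\psi_j,\qquad \dot\psi_j=A_j\psi_j,\qquad A_j=-\mathrm i\begin{pmatrix}z+z^{-1}&l_j-z^{-1}r_{j-1}^*\\ zr_{j-1}-l_j^*&0\end{pmatrix}.\tag{2.2}$$
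Let $T(z;X,X')$ be the propagator of (2.2) from $X=(j,s)$ to $X'=(j',s')$, with singular values $\sigma_1\ge\dots\ge\sigma_n$. The function
$$u_k^N(z;X,X')=N^{-1}\log\|\wedge^kT(z;X,X')\|=N^{-1}\log(\sigma_1\cdots\sigma_k)$$
is subharmonic in $z$. The monodromy is $M(z;X)=T(z;X,X+(N,0))$. The traces $\tau_k(z)=\mathrm{tr}\wedge^kM(z;X)$ do not depend on $X$. One has
$$T(1/\bar z)=J\,(T(z)^*)^{-1}J,\tag{2.3}$$
so $T\in G$ on the unit circle $\mathbb T$.

Let $T=g_\ell D\cdots g_1D$ and $|z|\le1$. Both $T$ and $z^{-\ell}T$ satisfy $T^*JT\le J$. This gives $\sigma_q\ge1$ and $\sigma_{q+1}\le|z|^\ell$. Using also $|\det T|=|z|^{p\ell}$ and (2.3), we get for all $z$
$$0\le\log\|\wedge^kT\|-\ell\log\|\wedge^kD\|\le k\sum_j\log\|g_j\|.\tag{2.4}$$
The matrix $z^{-\ell(k-q)_+}\wedge^kT$ is a polynomial of degree $\ell d_k$, where $d_k=\min(k,n-k,p,q)$. Hence the middle term of (2.4) is continuous on the Riemann sphere.

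*Local fields.* Write $\psi=(\psi^1,\psi^2)\in\mathbb C^p\oplus\mathbb C^q$ and $\psi'=T\psi$. For $|z|<1$, the inequality $T^*JT\le J$ says that $(\psi^1,\psi'^2)\mapsto(\psi'^1,\psi^2)$ is a contraction. Block elimination then gives, for the lower right block of $T$,
$$\log\|\wedge^qT(z)\|=\log|\det T^{22}(z)|+O(1),\tag{2.5}$$
uniformly in $\ell$ and $z$. The first term on the right is harmonic in the disc and equals $\sum_j\log|\det a_j|$ at $z=0$. In the scalar case its other Taylor coefficients are the conserved fields of [4], see Section 8.

*Initial states.* We make two assumptions on the law of $(g_j(0))$.

**(A1)** There are $C_0,P_0,P_1>0$, independent of $N$, such that the conditional law of each $g_j$ given all other sites lies between $C_0^{-1}\lambda_{P_1}$ and $C_0\lambda_{P_0}$.

**(A2)** There are shift invariant states $\langle\cdot\rangle_y$ on $G^{\mathbb Z}$, measurable and 1-periodic in $y$, such that for bounded continuous $F$ and $0<x\le1$,
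$$N^{-1}\sum_{0\le j<xN}F(g_j,\dots,g_{j+\ell})\to\int_0^x\langle F\rangle_y\,\mathrm dy\quad\text{in probability}.$$

Both hold for the local Gibbs states
$$Z^{-1}\exp\Big(-\sum_jV(j/N;g_j,\dots,g_{j+R})\Big)\prod_j\lambda_{P(j/N)}(\mathrm dg_j).\tag{2.6}$$
Here $V$ is bounded and continuous in the $g$'s, $P$ is bounded away from $0$ and $\infty$, and both are piecewise continuous in $j/N$, uniformly in the $g$'s. In this case (A2) follows from the exponential mixing of one-dimensional Gibbs measures with bounded finite range interaction. Domain walls are included.

Below, $C$ and $c$ are positive constants independent of $N$. A real number $y$ in place of a spacetime point stands for $(\lfloor yN\rfloor,0)$. The Laplacian is normalized by $\Delta\log|z|=\delta_0$.

## 3 Lyapunov exponents of the initial state

The following estimate is proved in Appendix B.

**Lemma 1.** *Let $F\ne0$ be a polynomial in the entries of $m$ complex $n\times n$ matrices, of degree at most $d$ in each. Let $\|F\|$ be the maximum of $|F|$ over contractions. Insert for these matrices distinct variables $g_j(0)$ or independent Haar unitaries. Conditionally on all other sites, $\mathbb E\log|F|\ge\log\|F\|-Cdm$.*

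Cut a segment of at most $N$ sites into $m$ blocks, and call the last site of each block a joint. Then $T=g^{(m)}B_m\cdots g^{(1)}B_1$, where the $B_b$ do not involve the joints. Conditionally on the other sites, and uniformly in $z$,
$$\mathbb E\Big|\log\|\wedge^kT\|-\sum_b\log\|\wedge^kB_b\|\Big|\le Cm,\tag{3.1}$$
and the same holds with $|\mathrm{tr}\wedge^kT|$ in place of $\|\wedge^kT\|$. The upper bounds are submultiplicativity. For the lower bounds, replace the joints by unitaries which align the singular vectors of consecutive $B_b$. The trace is then at least $\prod_b\|\wedge^kB_b\|$, and Lemma 1 applies.

Take blocks of length $\ell$ and average (3.1) over the $\ell$ positions of the grid. Then $u_k^N$ is within $C/\ell+o(1)$ of an empirical average, to which (A2) applies by (2.4) and uniform integrability. It follows that
$$\Phi^0_k(z,y)=\lim_{\ell\to\infty}\ell^{-1}\int_0^y\big\langle\log\|\wedge^k(g_\ell D\cdots g_1D)\|\big\rangle_w\,\mathrm dw\tag{3.2}$$
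exists uniformly in $z$. Set $\Gamma_k=\Phi_k^0(\cdot,1)$. For $y<y'\le y+1$,
$$u_k^N(z;y,y')\to\Phi_k^0(z,y')-\Phi_k^0(z,y),\qquad N^{-1}\log|\tau_k(z)|\to\Gamma_k(z).\tag{3.3}$$
The convergence is in $L^1(\mathbb P)$ for each $z$, with errors bounded uniformly in $z$. The function $\Phi_k^0(z,y)-y\log\|\wedge^kD\|$ is continuous on the sphere and Lipschitz in $y$.

For a vector $\phi\in\mathbb R^n$ we always write
$$\Phi_k=\phi_1+\dots+\phi_k,\qquad\theta_k=\phi_k-\phi_{k+1}=2\Phi_k-\Phi_{k-1}-\Phi_{k+1},$$
and we call $\phi$ ordered if all $\theta_k\ge0$. This defines $\phi^0$ and $\theta^0_k$. The vector $\partial_y\phi^0$ lists the local Lyapunov exponents, and $\gamma=\phi^0(\cdot,1)$ is their average.

On $\mathbb T$ the middle $|p-q|$ singular values equal one. We therefore set $\Omega_k=\mathbb C^*\setminus\mathbb T$ if $\min(p,q)<k<\max(p,q)$, and $\Omega_k=\mathbb C^*$ otherwise.

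**Lemma 2.** *Let $1\le k<n$ and $y<y'$.*

*(i) For $z\in\Omega_k$ one has $\theta_k^0(z,y')-\theta_k^0(z,y)\ge c(z)(y'-y)$ with $c(z)>0$.*

*(ii) If $\Phi_k^0(\cdot,y')-\Phi^0_k(\cdot,y)$ is harmonic on an open set, then so is $\Gamma_k$.*

For independent matrices, (i) is classical [22].

*Proof.* Let $\mathcal L(T)$ be either $\log(\sigma_k/\sigma_{k+1})(T(z))$, or $\int\Delta\chi\,\log\|\wedge^kT\|$ with a test function $\chi\ge0$. Then $\mathcal L\ge0$ on all products $g_\ell D\cdots g_1D$, and $\mathcal L$ obeys (3.1). If $\mathcal L$ is bounded, its growth rate vanishes on every interval.

Suppose it is unbounded. For a large $K$, choose a block length $\ell$ such that $\mathcal L(B)>K$ on a nonempty open set of configurations. Cut $[yN,y'N)$ into blocks of this length, and mark those with $\mathcal L(B_b)>K$. By (A1) each is marked with probability at least $c$. The marks do not depend on the joints. Now apply (3.1), keeping only the last joint and the joints adjacent to marked blocks. The conditional mean of $\mathcal L(T)$ is at least $K-2C$ times the number of marks, minus $C$. So the growth rate is at least $c(y'-y)$.

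This dichotomy proves (ii). For (i) we need unboundedness. On $\mathbb T$ a single suitable $g$ suffices. For $|z|<1$, Lemma B of Appendix B shows that the products fill an open subset of $PGL_n(\mathbb C)$. One of them has eigenvalues of distinct moduli, and we take its powers. For $|z|>1$ use (2.3). ∎

## 4 Hydrodynamic equations

Put $\omega=x\log|z|+t\,\mathrm{Im}(z+z^{-1})$. Let $\phi^{\rm vac}(z;x,t)$ have $p$ components equal to $\omega$ and $q$ equal to $0$. The $\omega$'s come first for $|z|\ge1$ and last for $|z|\le1$.

A continuous function $\phi:\mathbb C^*\to\mathbb R^n$ solves the *hydrodynamic problem at* $(x,t)$ if the following hold for $1\le k<n$.

**(H1)** $\Phi_n=p\,\omega$, the difference $\phi-\phi^{\rm vac}$ is bounded, and $\theta_k=0$ outside $\Omega_k$.

**(H2)** For every real $y$, the function $\Phi_k-\Phi_k^0(\cdot,y)$ is subharmonic on $\{\theta_k>\theta_k^0(\cdot,y)\}$ and superharmonic on $\{\theta_k<\theta_k^0(\cdot,y)\}$.

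**Theorem 3.** *Let $p,q\ge1$ and assume (A1), (A2). For every $(x,t)\in\mathbb R^2$ the hydrodynamic problem has exactly one solution $\phi(\cdot\,;x,t)$. If $X_N/N\to(x,t)$ and $X_N'/N\to(x',t')$, then*
$$N^{-1}\log\sigma_i\big(T(z;X_N,X_N')\big)\to i\text{-th largest component of }\phi(z;x',t')-\phi(z;x,t)$$
*in $L^1_{\rm loc}(\mathbb C^*)$, in probability. If $t=t'$ and $x<x'$, this vector is already ordered, so that*
$$u_k^N(z;X_N,X_N')\to\Phi_k(z;x',t)-\Phi_k(z;x,t).\tag{4.1}$$

Thus $\partial_x\phi$ is the local Lyapunov spectrum at time $t$. By (2.5), the case $k=q$ of (4.1) also gives the convergence of all Taylor coefficients of $N^{-1}\log|\det T^{22}|$, among them the log intensity.

*Differential form.* To interpret (H2), suppose for this paragraph only that all quantities are smooth. Let $\rho_k=\Delta\partial_x\Phi_k$ be the density of species $k$, and $\mathsf n_k=\rho_k/\partial_x\theta_k$ its occupation number. Define $Y_k(z;x,t)$ by $\theta^0_k(z,Y_k)=\theta_k(z;x,t)$. Then (H2) reads
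$$\Delta\Phi_k(z;x,t)=\int_0^{Y_k(z;x,t)}\rho^0_k(z,y)\,\mathrm dy.$$
Differentiation gives $\mathsf n_k=\mathsf n^0_k(z,Y_k)$. It also shows that $f=\partial_x\Phi$ and $f=\partial_t\Phi$ both solve the nested dressing equation
$$\Delta f_k=\mathsf n_k\,(2f_k-f_{k-1}-f_{k+1}).$$
With $v_k=-\partial_t\theta_k/\partial_x\theta_k$ one arrives at
$$\partial_t\rho_k+\partial_x(v_k\rho_k)=0,\qquad\partial_t\mathsf n_k+v_k\partial_x\mathsf n_k=0.\tag{4.2}$$

*Proof of uniqueness.* Let $\phi,\phi'$ be two solutions and $W_k=\Phi_k-\Phi'_k$, so that $W_0=W_n=0$. Set
$$w(z)=\max\Big(0,\max_{0<k<n}\frac{W_k(z)}{k(n-k)}\Big).$$
Suppose $w(z_*)>0$, with the maximum attained at $k$. At $z_*$ we then have
$$\theta_k-\theta'_k=2W_k-W_{k-1}-W_{k+1}\ge2w>0.$$
Hence $z_*\in\Omega_k$. By Lemma 2(i) there are $y<y'$ with $\theta_k'<\theta_k^0(y)<\theta^0_k(y')<\theta_k$ near $z_*$. By (H2), near $z_*$,
$$\Delta W_k\ge\Delta\big(\Phi_k^0(y')-\Phi_k^0(y)\big)\ge0.\tag{4.3}$$
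So $w$ has the local submean property everywhere. A bounded subharmonic function on $\mathbb C^*$ is constant, hence so is $w$.

Suppose the constant is positive. By the strong maximum principle each set $\{W_k=k(n-k)w\}$ is open as well as closed, so one of them is all of $\mathbb C^*$. Then (4.3) and Lemma 2(ii) make $\Gamma_k$ harmonic on $\mathbb C^*$. This is impossible, because its slopes in $\log|z|$ at $0$ and $\infty$ differ by $d_k\ge1$. Thus $w=0$. Exchanging $\phi$ and $\phi'$ gives $\phi=\phi'$. ∎

The rest of the theorem is proved in Sections 5 to 7.

## 5 Separation of the zeros

The zeros of $\tau_k$ are the conserved rapidities of species $k$. We show that most of them are not exponentially close to another zero of any species.

**Proposition 4.** *Let $\tau=\tau_1\cdots\tau_{n-1}$, let $K\subset\mathbb C^*$ be compact, and let $\epsilon>0$. Counted with multiplicity, the number of zeros $\zeta\in K$ of $\tau$ with*
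$$N^{-1}\log|\tau'(\zeta)|<\sum_{k<n}\Gamma_k(\zeta)-\epsilon$$
*is $o(N)$ in probability.*

*Proof.* Let $[z,w]$ be the chordal distance, with diameter one. For a polynomial $f$ of formal degree $d$, with zeros $z_i$ on the sphere, write
$$|f|_s(z)=|f(z)|(1+|z|^2)^{-d/2}=\mathrm e^{\kappa(f)}\prod_i[z,z_i].$$
Then $\kappa(f)-d/2$ is the spherical mean of $\log|f|_s$. If $\tilde f$ has formal degree $\tilde d$,
$$\begin{aligned}\log|\mathrm{Disc}f|&=(2d-2)\kappa(f)+\sum_{i\ne j}\log[z_i,z_j],\\ \log|\mathrm{Res}(f,\tilde f)|&=\tilde d\,\kappa(f)+\sum_i\log|\tilde f|_s(z_i).\end{aligned}\tag{5.1}$$

Take $F=\prod_{k<n}z^{-N(k-q)_+}\tau_k$, of formal degree $pqN$. By (3.3), $N^{-1}\log|F|_s$ converges in $L^1$, jointly in $z$ and the randomness, to a continuous function $U$ on the sphere. Hence $\kappa(F)/N\to\kappa_\infty$, the measure $N^{-1}\sum_i\delta_{z_i}$ converges to some $\varrho$, and $U=\kappa_\infty+\int\log[\cdot,w]\varrho(\mathrm dw)$. Put
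$$e_i=U(z_i)-\kappa_\infty-N^{-1}\sum_{j\ne i}\log[z_i,z_j].$$
It suffices to prove $\mathbb E\,N^{-1}\sum_i|e_i|\to0$.

Clearly $e_i\ge-C$. Replacing $[z,w]$ by $\max([z,w],\delta)$ and using Dini's theorem as $\delta\to0$ shows that $\min_ie_i\ge-o(1)$ in probability. By (5.1) it remains to prove
$$\liminf N^{-2}\,\mathbb E\log|\mathrm{Disc}F|\ge pq\,\kappa_\infty+\int U\mathrm d\varrho.\tag{5.2}$$

Cut the ring into blocks of lengths $\ell_b\in[\ell,2\ell]$. As a polynomial in the joints, $\mathrm{Disc}F$ has degree at most $CN$ in each. Replace the joints by
$$u_{b+1}\,\mathrm{diag}(1,\lambda,\dots,\lambda^{n-1})\,v_b,\qquad u_b,v_b\in U(n),\quad|\lambda|=1.$$
Up to a power of $\lambda$, $F$ becomes a polynomial in $\lambda$ with constant term
$$\tilde F=\prod_bf_b,\qquad f_b=\prod_{k<n}z^{-\ell_b(k-q)_+}{\det}_k(v_bB_bu_b),$$
where $\det_k$ is the leading principal minor. The maximum principle in $\lambda$ gives $\|\mathrm{Disc}F\|\ge|\mathrm{Disc}\tilde F|$. Let the $u_b,v_b$ be independent Haar unitaries. By Lemma 1,
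$$\mathbb E\log|\mathrm{Disc}F|\ge\sum_b\mathbb E\log|\mathrm{Disc}f_b|+\sum_{b\ne b'}\mathbb E\log|\mathrm{Res}(f_b,f_{b'})|-CN^2/\ell.\tag{5.3}$$

The first sum is at least $-C(\ell)N$ by Lemma 1, provided $\mathrm{Disc}f_b$ is not the zero polynomial. To check this, set all $g_j=1$, so that $B_b=D^{\ell_b}$. For generic $u,v$ the extreme coefficients of $f_b$ do not vanish, so there is no zero at $0$ or $\infty$. The minors $\det_k$ are distinct irreducible polynomials, so their product defines a reduced hypersurface. The map $(z,v)\mapsto vD^{\ell_b}u$ is a submersion onto $GL_n$. By Sard's theorem, for generic $v$ the curve $z\mapsto vD^{\ell_b}u$ meets the hypersurface only at smooth points and transversally. Hence all zeros are simple.

For the second sum, let $H_b$ be $\log|f_b|_s$ with each minor replaced by $\|\wedge^kB_b\|$. Then $\log|f_b|_s\le H_b$. By Lemma 1, the average of $\log|f_b|_s$ over $u_b,v_b$ is at least $H_b-C$ at every point of the sphere. We also have
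$$\limsup_N\ \mathbb E\sup_z\Big(U-N^{-1}\sum_bH_b\Big)_+\le C/\ell.\tag{5.4}$$
At each fixed $z$ this follows from submultiplicativity and (3.3), with the error $CN^{-1}\sum_b\log\|g^{(b)}\|$, which does not depend on $z$. It extends to all $z$ by a finite net, since for fixed $\ell$ the mean modulus of continuity of $H_b$ is controlled by (2.4) and (A1).

The zeros of $f_b$ do not depend on $u_{b'},v_{b'}$. So (5.1) and (5.4) bound the second sum in (5.3), divided by $N^2$, from below by
$$\mathbb E\Big(pq\,N^{-1}\kappa(\tilde F)+N^{-1}\sum_{\tilde F(\zeta)=0}U(\zeta)\Big)-C/\ell-o(1).$$
By (3.1), $N^{-1}\log|\tilde F|_s$ is within $C/\ell+o(1)$ of $U$ in $L^1$. Hence the expectation tends to the right side of (5.2) as $N\to\infty$ and then $\ell\to\infty$. ∎

## 6 Transfer matrices at later times

At times of order $N$ we no longer have (A1). Invariance still shows that the law is at most $C_0^N\lambda_{P_0}^{\otimes N}$. This is enough, because a cancellation in the transfer matrix would have to occur at many values of $z$ at once.

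Call a deterministic sequence $X_N=(j_N,s_N)$ *tight* if, for each $i\ge0$, the laws of $g_{j_N+i}(s_N)$ are tight.

**Proposition 5.** *Let $X_N$ and $X'_N=(j_N',s_N)$ be tight, with $j_N'-j_N\to\infty$ and $j_N+N-j_N'\to\infty$. Then, locally in Lebesgue measure and in probability,*
$$u_k^N(\cdot\,;X_N,X_N')+u_k^N(\cdot\,;X_N',X_N+(N,0))\to\Gamma_k.\tag{6.1}$$

*Proof.* Let $E_N(z)$ be the left side minus $N^{-1}\log|\tau_k|$. Then $E_N\ge-C/N$. By (3.3) and (2.3) it suffices to show that $E_N\to0$ in measure in the unit disc.

Fix $\epsilon>0$ and distinct points $z_1,\dots,z_m$ of the punctured disc. Let $r_0$ be the length given by Lemma B. Write the two transfer matrices as $BS$ and $B'S'$, where $S,S'$ are the first $r_0$ steps. Then $\tau_k=\mathrm{tr}\wedge^k(B'S'BS)$. This is a polynomial of degree $2k$ in $(S,S')$. Its norm is comparable to $\|\wedge^kB\|\|\wedge^kB'\|$, because the matrices $\wedge^kS$ span all endomorphisms of $\wedge^k\mathbb C^n$.

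Work under $\lambda_{P_0}^{\otimes N}$. Condition on the sites in $B,B'$, and restrict to the event that $\|g_j\|\le R$ for the $2r_0$ sites in $S,S'$. By Lemma B, the matrices $S(z_i),S'(z_i)$, taken modulo scalars, have a bounded joint density of compact support. Apply the Remez inequality (B.1) at each $z_i$. The probability that $E_N(z_i)>\epsilon$ for all $i$ is then at most $C\mathrm e^{-c\epsilon mN}$, where $c$ depends only on $n$.

Choose $m$ with $c\epsilon m>\log C_0$. The probability then tends to zero under the true law as well, and tightness lets us send $R\to\infty$. Integrating over $z_1,\dots,z_m$ shows that the $m$-th moment of the area of $\{E_N>\epsilon\}$ tends to zero. ∎

Call $X_N$ *regular* if $N^{-1}\log\|\wedge^kM(\cdot\,;X_N)\|\to\Gamma_k$ for all $k$, in the sense of (6.1). This quantity lies between $N^{-1}\log|\tau_k|-C/N$ and the left side of (6.1). So (6.1) implies regularity. Sequences at time zero are regular by (3.1) and (3.3).

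Conservation of the log intensity gives $\sum_j\mathbb E\log\|g_j(s)\|\le CN$. Every window of $\delta N$ sites therefore contains a $j$ with $\sum_{i\ge0}2^{-i}\mathbb E\log\|g_{j+i}(s)\|\le C/\delta$. Such sites form tight sequences. Letting $\delta\to0$ slowly, we obtain two facts.

- Every sequence $(j_N,s_N)$ lies between two regular sequences $(j_N^\pm,s_N)$ with $j_N^+-j_N^-=o(N)$.
- For $x<x'<x+1$, (6.1) holds for some sequences with $X_N/N\to(x,t)$ and $X'_N/N\to(x',t)$.

## 7 The Euler limit

We first treat finitely many regular sequences with $X_N/N$ convergent, together with the rational points $y$ at time zero. We write $X$ for $X_N$.

Every subsequence has a further one along which the following hold almost surely:

- the limits in (3.3) and in the definition of regularity, for almost every $z$, and those in (3.3) also in $L^1_{\rm loc}$;
- the conclusion of Proposition 4;
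- the convergence of $N^{-1}\sum\log\|g_j(0)\|$ over rational intervals, to at most $C$ times their length.

Fix such a realization. We pass freely to further subsequences and show that every limit solves (H1), (H2). Uniqueness then gives convergence.

Any two points can be joined by a path which moves in space only at $s=0$. As $A_j$ is bounded, all $u_k^N$ are locally uniformly bounded on $\mathbb C^*$.

*Floquet solutions.* For almost every $z$, the coefficients $\tau_k$ of the characteristic polynomial of $M$ grow at rates $\Gamma_k$. By Lemma 2 these are strictly concave in $k$. Hence the eigenvalues of $M$ satisfy $|\mu_i|=\mathrm e^{N\gamma_i+o(N)}$. Let $v_i$ be unit eigenvectors of $M(z;0)$ and put
$$\phi_i^N(z;X)=N^{-1}\log\|T(z;0,X)v_i\|.$$

For regular $X$, write $M(z;X)$ in Schur form as $\mathrm{diag}(\mu)R$, with $R$ unipotent upper triangular. The minor with rows $1,\dots,k$ and columns $1,\dots,k-1,j$ equals $\mu_1\cdots\mu_kR_{kj}$. Regularity therefore gives $|R_{kj}|\le\mathrm e^{o(N)}$. The eigenvector $\xi$ for $\mu_i$, normalized by $\xi_i=1$, satisfies
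$$\xi_k=\frac{\mu_k}{\mu_i-\mu_k}\sum_{j>k}R_{kj}\xi_j,\qquad k<i.$$
The prefactor tends to $-1$. So the matrix of unit eigenvectors and its inverse have norm $\mathrm e^{o(N)}$. Since $T(X,X')$ maps eigenvectors to eigenvectors,
$$u_k^N(X,X')=\text{sum of the }k\text{ largest components of }\phi^N(X')-\phi^N(X),\ \text{up to }o(1).\tag{7.1}$$
For $0<y<1$, apply this to the pairs $(0,y)$ and $(y,1)$. With (3.3) we get matching upper and lower bounds, so $\phi^N(y)\to\phi^0(y)$. This extends to all rational $y$, because a shift by one period adds $\gamma+o(1)$.

*Continuity.* By compactness of bounded families of subharmonic functions, we may assume that $u_k^N(-L,X)$ and $u_k^N(X,L)$ converge in $L^1_{\rm loc}$ and almost everywhere, for all integers $L$. By (7.1) with large $L$, $\phi^N(X)$ converges almost everywhere to a locally bounded function $\phi$.

On a compact subset of $\Omega_k$ and for large $L$, the two subharmonic limits are $L\Gamma_k+\Phi_k$ and $L\Gamma_k-\Phi_k$. They are upper semicontinuous and have a continuous sum. So $\Phi_k$ is continuous on $\Omega_k$.

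We use Hartogs' lemma [23, Theorem 4.1.9] in the following form: if subharmonic functions converge in $L^1_{\rm loc}$ to a continuous $u$, then they are at most $u+o(1)$ on compact sets.

If $|p-q|\ge2$ we must still treat $z_*\in\mathbb T$. Let $k=\min(p,q)$ and let $L$ be large. On $\mathbb T$ one has $u^N_{k+1}(-L,X)=u^N_k(-L,X)$. On a short arc around $z_*$ this is at most $\Phi_k(z_*)+L\Gamma_k(z_*)+\epsilon$. The maximum principle on both sides of the arc extends the bound on $u_{k+1}^N$, with $2\epsilon$, to a fixed neighbourhood of $z_*$. So the middle $|p-q|$ components of $\phi$ have nonpositive upper limit at $z_*$. By (2.3), $\phi_i(1/\bar z)=-\phi_{n+1-i}(z)$, and hence they tend to zero.

Thus $\phi$ is continuous on $\mathbb C^*$, and $\theta_k=0$ outside $\Omega_k$. By (7.1), every $u_k^N(X,X')$ has a continuous limit $u_k(X,X')$.

*Proof of (H1).* The value of $\Phi_n$ follows from $\det T$. By symmetry it is enough to bound $\phi-\phi^{\rm vac}$ for $|z|<1$. For a solution of (2.2),
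$$\langle\psi_{j+1},J\psi_{j+1}\rangle=|z|^2\|\psi^1_j\|^2-\|\psi^2_j\|^2\le\langle\psi_j,J\psi_j\rangle.$$
Solutions which decay as $j\to\infty$ therefore obey $\|\psi^2\|\le|z|\|\psi^1\|$. They form a space of dimension at most $p$. Since $\gamma_{q+1}\le\log|z|$, it is spanned by the Floquet solutions with $i>q$.

For $i\le q$ we have $|\mu_i|\ge1$ and $(|\mu_i|^2-1)\langle\psi,J\psi\rangle\le-(1-|z|^2)\|\psi^1\|^2$. This gives $\|\psi^1\|\le\|\psi^2\|$. The form of $A_j$ now yields
$$\big|\partial_s\log\|\psi^2\|\big|\le2\quad(i\le q),\qquad\big|\partial_s\log\|\psi^1\|-\mathrm{Im}(z+z^{-1})\big|\le2\quad(i>q).$$
Approximating $x$ by rationals at time zero, we get
$$|\phi_i(z)-\phi_i^0(z,x)-\phi_i^{\rm vac}(z;0,t)|\le2|t|.$$
Together with (2.4) this proves (H1).

*Counting the zeros.* Fix $k$ and an integer $m\ge3$. To each zero $\zeta$ of $\tau_k$ assign a center $\xi\in m^{-1}\mathbb Z$, defined modulo 1, which maximizes
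$$(u_k-u_k^N)(\zeta;\xi-1/m,\xi+1/m).$$
For a bounded interval $I$, let $n_I(\zeta)$ count the representatives of the center in $I$. Along a subsequence, $N^{-1}\sum_\zeta n_I(\zeta)\delta_\zeta$ converges to a measure $\pi_m(I)$ on $\mathbb C^*$. For a half-open interval of length one, $\pi_m(I)=\Delta\Gamma_k$.

**Lemma 6.** *Let $z_*\in\Omega_k$ and let $y_-<y$ be rational. Suppose $\phi(z_*;X)-\phi^0(z_*,y_-)$ is ordered. Suppose also that $X=y$ or $\theta_k(z_*;X)>\theta^0_k(z_*,y)$. For each $\eta>0$, in some neighbourhood of $z_*$,*
$$\Delta\big(\Phi_k(X)-\Phi_k^0(y_-)\big)\ge(1-\eta)\,\pi_m(I),\qquad I=[y_-+1/m,\,y-1/m].$$

*Proof.* Choose $L\in\mathbb N$ so large that $y_+=y_-+L$ exceeds $y$ and $\phi^0(z_*,y_+)-\phi(z_*;X)$ is ordered. Only finitely many spacetime points occur below: $X$, $y$, $y_\pm$ and points of the grid $m^{-1}\mathbb Z$. For two of them define the deficit
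$$\delta_i(X',X'')=u_i(z_*;X',X'')-u_i^N(z;X',X'').$$
Fix a small $\epsilon$. On a small disc around $z_*$, all limit functions vary by less than $\epsilon$. By Hartogs' lemma, for large $N$, all $\delta_i\ge-\epsilon$ there, and $|\tau_i|\le\mathrm e^{N(\Gamma_i(z_*)+\epsilon)}$.

By submultiplicativity the deficit is superadditive along any chain of points whose increments of $\phi(z_*)$ are ordered. Constants in $O(\epsilon)$ may depend on $n,m,L$. We consider zeros $\zeta$ in the concentric disc of half the radius.

*Step 1. The other species have no deficit near $\zeta$.* By Proposition 4, all but $o(N)$ zeros of $\tau_k$ satisfy
$$|\tau_k'(\zeta)|\ge\mathrm e^{N(\Gamma_k(z_*)-O(\epsilon))},\qquad|\tau_i(\zeta)|\ge\mathrm e^{N(\Gamma_i(z_*)-O(\epsilon))}\quad(i\ne k).$$
We keep only these. Let $s_0=C_1\epsilon$ with $C_1$ large. By Cauchy's estimates, on $|z-\zeta|\le2\mathrm e^{-Ns_0}$ we have $\tau_k(z)\sim\tau_k'(\zeta)(z-\zeta)$ and $\tau_i(z)\sim\tau_i(\zeta)$. In particular the discs $|z-\zeta|\le\mathrm e^{-Ns_0}$ are disjoint.

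Since $T(y_-,y_+)=M^L$, the spectral radius gives $\|\wedge^iT(y_-,y_+)\|\ge c|\tau_i|^L$. By superadditivity, throughout the disc,
$$\delta_i(y_-,X),\ \delta_i(y_-,y)=O(\epsilon)\qquad(i\ne k).\tag{7.2}$$
On its boundary circle the same holds for $i=k$.

*Step 2. Species $k$ has a deficit at its center.* Let $\vartheta>0$ be the smallest increment of $\theta_k^0(z_*,\cdot)$ over a grid interval, and put $s_1=\vartheta/(2m+2)$. We claim that at $z=\zeta$ some double grid interval has $\delta_k>s_1$.

Let $K_1,\dots,K_m$ be the matrices $\wedge^kT(\zeta)$ for the grid intervals of one period, and let $h_b$ be the corresponding values of $u_k(z_*)$. The product of the two largest singular values of $\wedge^kT$ is $\|\wedge^{k-1}T\|\|\wedge^{k+1}T\|$. Hence
$$\|K_b\|\le\mathrm e^{N(h_b+\epsilon)},\qquad\sigma_1(K_b)\sigma_2(K_b)\le\mathrm e^{N(2h_b-\vartheta+2\epsilon)}.$$
If the claim fails, then $\|K_{b+1}K_b\|\ge\mathrm e^{N(h_b+h_{b+1}-s_1)}$ for all $b$ modulo $m$. It follows that $\sigma_2(K_b)\le\mathrm e^{N(h_b-\vartheta+s_1+3\epsilon)}$.

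For the best rank one approximations $\hat K_b$ we then have
$$|\mathrm{tr}\,\hat K_m\cdots\hat K_1|=\prod_b\frac{\|\hat K_{b+1}\hat K_b\|}{\|\hat K_b\|}\ge\mathrm e^{N(\Gamma_k(z_*)-ms_1-O(\epsilon))}.$$
Restoring the $K_b$ changes the trace by at most $\mathrm e^{N(\Gamma_k(z_*)-\vartheta+s_1+O(\epsilon))}$, which is exponentially smaller. This contradicts $\tau_k(\zeta)=0$ and proves the claim.

So the double interval at the center has $\delta_k\ge s_1-O(\epsilon)$ at $\zeta$. By Cauchy's estimate this persists on the circle $|z-\zeta|=\mathrm e^{-Ns_1}$. Superadditivity over its periodic translates gives, on this circle,
$$\delta_k(y_-,y)\ge s_1n_I(\zeta)-O(\epsilon).\tag{7.3}$$

*Step 3. Passage from $y$ to $X$.* Suppose $X\ne y$, and let $\varphi=\phi(z_*;X)-\phi^0(z_*,y)$. The set $S=\{i:\varphi_i\ge\varphi_k\}$ contains $k$ but not $k+1$. The Gelfand-Naimark inequality [24, Theorem III.4.5] states
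$$\prod_{i\in S}\sigma_i(AB)\le\|\wedge^{|S|}A\|\prod_{i\in S}\sigma_i(B).$$
Apply it with $A=T(y,X)$ and $B=T(y_-,y)$. Then $N^{-1}\log\|\wedge^{|S|}A\|\le\sum_{i\in S}\varphi_i+\epsilon$. By (7.2), and since $k\in S$, $k+1\notin S$,
$$N^{-1}\sum_{i\in S}\log\frac{\sigma_i(AB)}{\sigma_i(B)}=\sum_{i\in S}\varphi_i-\delta_k(y_-,X)+\delta_k(y_-,y)+O(\epsilon).$$
Hence (7.3) also holds for $\delta_k(y_-,X)$.

*Step 4. Jensen's formula.* Between the radii $\mathrm e^{-Ns_1}$ and $\mathrm e^{-Ns_0}$, the circular mean of $u^N_k(y_-,X)$ increases by at least $s_1n_I(\zeta)-O(\epsilon)$. So $\Delta u_k^N(y_-,X)$ has mass at least $N^{-1}(n_I(\zeta)-O(\epsilon)/s_1)$ in the larger disc. For small $\epsilon$ the mass is at least $N^{-1}(1-\eta)n_I(\zeta)$, since it is nonnegative and $n_I$ is an integer.

Sum over the disjoint discs and let $N\to\infty$. Near $z_*$ the limit $u_k(y_-,X)$ equals $\Phi_k(X)-\Phi_k^0(y_-)$, because the $k$-th gap is positive there. ∎

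*Proof of (H2).* With $X=y$, Lemma 6 gives on $\Omega_k$, for all rational $y_-<y$,
$$\pi_m[y_-+1/m,\,y-1/m]\le\Delta\big(\Phi^0_k(y)-\Phi^0_k(y_-)\big).$$
Apply this to the complement of an interval within a whole number of periods. For large $m$ the result is
$$\pi_m[y_-+1/m,\,y-1/m]\ge\Delta\big(\Phi^0_k(y-2/m)-\Phi^0_k(y_-+2/m)\big).$$

Now let $z_*$ lie in $O=\{\theta_k(X)>\theta_k^0(y)\}\subset\Omega_k$. Use Lemma 6 with $y_-$ a sufficiently negative integer and $\eta^{-1}=m(y-y_-+1)$. Near $z_*$ we obtain
$$\Delta\big(\Phi_k(X)-\Phi^0_k(y)\big)\ge-m^{-1}\Delta\Gamma_k-\Delta\big(\Phi_k^0(y)-\Phi^0_k(y-2/m)\big)-\Delta\Phi_k^0(2/m).$$
The right side does not depend on $z_*$, so the inequality holds on all of $O$. It tends to zero as $m\to\infty$. This proves the first half of (H2) for rational $y$, and for real $y$ by continuity.

The second half follows in the same way with $T(X,y_+)=T(y,y_+)T(X,y)$ in place of $T(y_-,X)$. Here the Gelfand-Naimark inequality is used for the transposed matrices.

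*End of the proof of Theorem 3.* We have shown existence, and convergence for regular sequences.

An arbitrary sequence lies between regular ones $X_N^\pm$ with the same macroscopic limit, so $u_q^N(X^-,X^+)\to0$. By (2.5) and harmonicity, the log intensity between $X^-$ and $X^+$ is $o(N)$. The transfer matrix from $X_N^-$ to $X_N$ and its inverse therefore have norm $\mathrm e^{o(N)}$. Convergence thus holds for all sequences.

Finally let $x<x'<x+1$. The two terms in (6.1) have limits at least $\Phi_k(x',t)-\Phi_k(x,t)$ and $\Phi_k(x+1,t)-\Phi_k(x',t)$. These lower bounds add up to $\Gamma_k$, so both are attained. This is (4.1). Longer intervals follow by adding ordered increments. ∎

## 8 The scalar lattice

Let $p=q=1$. We use the notation of [4]: $\rho_j^2=1-|\alpha_j|^2$, $Q^{[0]}_j=-\log\rho_j^2$, and $Q_j^{[m]}=(\mathcal C^m)_{jj}$, with $\mathcal C$ the CMV matrix. The periodic lattice is started from the local GGE
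$$Z^{-1}\prod_j\mathrm d^2\alpha_j\,(\rho_j^2)^{P(j/N)-1}\exp\Big(-\sum_j\sum_{m=1}^{m_0}\mathrm{Re}\big[\mu_m(j/N)Q^{[m]}_j\big]\Big),\tag{8.1}$$
with parameters as in (2.6). Let $\nu^0(y)$ and $\rho_Q^0(w,y)$ be its local log intensity and density of states. Define
$$\mathsf Tf(w)=2\int_0^{2\pi}\log|\mathrm e^{\mathrm iw}-\mathrm e^{\mathrm iw'}|f(w')\,\mathrm dw',$$
which is the kernel in [4, Eq. (3.22)]. Write $\langle f\rangle=\int_0^{2\pi}f\,\mathrm dw$.

**Corollary 7.** *For (8.1), all sums $N^{-1}\sum_{xN\le j<x'N}Q_j^{[m]}(tN)$ converge in probability to deterministic limits. Suppose that $\nu^0,\rho_Q^0$ are continuous and $\rho_Q^0>0$. Then the limits are the integrals over $[x,x']$ of $\nu$ for $m=0$, and of $\langle\nu\rho_{\mathsf p}\mathrm e^{\mathrm imw}\rangle$ for $m\ge1$. The fields $\nu,\rho_{\mathsf p}$ are continuous and solve, weakly and for all times,*
$$\partial_t\nu+2\partial_xq_{1-}=0,\qquad\partial_t(\nu\rho_{\mathsf p})-2\partial_x\big((v^{\rm eff}-q_{1-})\rho_{\mathsf p}\big)=0.\tag{8.2}$$
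*Here $f^{\rm dr}=(1-\mathsf T\rho_\mu)^{-1}f$, $\rho_{\mathsf p}=\rho_\mu1^{\rm dr}$, $\rho_{\mathsf p}v^{\rm eff}=\rho_\mu\sin^{\rm dr}$, and $q_{1-}=\nu\langle\rho_{\mathsf p}\sin\rangle$.*

These are the equations [4, Eq. (5.21)].

*Proof.* By Appendix A, (2.1) is the scalar lattice with $\alpha_{j+N}=\mathrm e^{\mathrm i\vartheta}\alpha_j$ and conserved $\vartheta$. Under the a priori measure, $\vartheta$ is uniform and independent of $\alpha_0,\dots,\alpha_{N-1}$. So the twisted version of (8.1) has the form (2.6).

The determinant formula for Szegő polynomials [25, Section 4.2] gives $|T^{22}(z)|=|\det(1-z\bar{\mathcal C}_\Lambda)|\prod_j\rho_j^{-1}$. Here $\mathcal C_\Lambda$ is the principal submatrix on the segment without its first site. Since $\mathrm{tr}\,\mathcal C_\Lambda^m=\sum_jQ_j^{[m]}+O(m)$, (2.5) and (4.1) give convergence in the twisted case.

To remove the twist, let $\alpha$ have law (8.1) and put $\tilde\alpha_j=\mathrm e^{\mathrm ij\vartheta/N}\alpha_j$, with $\vartheta$ uniform. Each $Q^{[m]}_j$ changes by $O(1/N)$. So the law of $\tilde\alpha$ has bounded density relative to the twisted GGE, and convergence holds for it.

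The field $\mathrm e^{-\mathrm ij\vartheta/N}\tilde\alpha_j(s)$ evolves by $\cos(\vartheta/N)$ times the AL vector field minus $\sin(\vartheta/N)$ times that of the Schur flow. The two flows commute and have bounded local currents [4]. At $s=tN$ this field therefore arises from $\alpha(s)$ by running both flows for bounded times. That changes the sums over $j$ only by $O(1)$.

It remains to identify the limit. The determinant formula gives
$$\partial_y\Phi_1^0=\tfrac12\nu^0+\int\log|z-\mathrm e^{\mathrm iw}|\,\rho_Q^0\,\mathrm dw.$$
On $\mathbb T$ we have $\partial_y\theta^0=\nu^0+\mathsf T\rho_Q^0$, which is positive by Lemma 2. Define $F$ by $F(w,\theta^0(w,y))=\int_0^y\rho_Q^0$. Then $\partial_\theta F$ is continuous and positive.

By (H2), $\Delta\Phi_1$ is carried by $\mathbb T$ and has density $\mathcal N(w)=F(w,\theta(w))$. By (H1) and Liouville's theorem,
$$\Phi_1=\tfrac12h+t\,\mathrm{Im}\,z+\int\log|z-\mathrm e^{\mathrm iw}|\,\mathcal N\,\mathrm dw$$
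for a constant $h$, and $\langle\mathcal N\rangle=x$. The hydrodynamic problem is thus equivalent to
$$\theta=h+2t\sin w+\mathsf TF(\cdot,\theta),\qquad\langle F(\cdot,\theta)\rangle=x.\tag{8.3}$$

Put $\rho_\mu=\partial_\theta F>0$. The operator $\mathsf T$ is compact on $C(\mathbb T)$ and nonpositive on $L^2$. Hence $1-\mathsf T\rho_\mu$ is invertible and $\langle\rho_\mu1^{\rm dr}\rangle>0$. By the implicit function theorem and uniqueness, $(\theta,h)$ is $C^1$ in $(x,t)$. With $\nu=\partial_xh$,
$$\partial_x\mathcal N=\nu\rho_\mu1^{\rm dr},\qquad\partial_t\mathcal N=\rho_\mu\big(\partial_th\;1^{\rm dr}+2\sin^{\rm dr}\big).$$
The constraint in (8.3) gives $\nu\langle\rho_{\mathsf p}\rangle=1$. As $\rho_\mu(1-\mathsf T\rho_\mu)^{-1}$ is symmetric, it also gives $\partial_th=-2q_{1-}$. Equality of the mixed derivatives of $h$ and $\mathcal N$ is (8.2). ∎

## 9 Discussion

The proof uses neither the average currents nor local equilibrium. At time zero it needs the separation of the conserved zeros and the positivity of the Lyapunov gaps. At later times it needs only the comparison with an invariant measure.

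The local fields in (2.5) see only $\Phi_q$. For $n>2$ the hydrodynamic problem couples $\Phi_q$ to the other partial sums. In (4.2) the species $k$ interacts with $k$ and $k\pm1$, as in a nested Bethe ansatz.

Several questions remain open here. We obtain no rate of convergence, in contrast to [12], and we do not show that the local state at later times is a GGE. For $n>2$ the equations are established in the integrated form (H1), (H2), while (4.2) presupposes smoothness. The focusing lattice is not covered, since its matrices $A_j$ are unbounded.

## A Lax pair and gauge

The compatibility condition for (2.2) is $\dot g_j=A_{j+1}g_j-g_jDA_jD^{-1}$. The coefficients of $z$ and $z^{-1}$ cancel because
$$\begin{pmatrix}1&0\\r&0\end{pmatrix}g=g\begin{pmatrix}1&l\\0&0\end{pmatrix},\qquad\begin{pmatrix}1&-r^*\\0&0\end{pmatrix}g=g\begin{pmatrix}1&0\\-l^*&0\end{pmatrix}.$$
The constant term is (2.1). In blocks it reads
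$$\begin{aligned}\dot a_j&=-\mathrm i(l_{j+1}c_j-b_jr_{j-1}),&\dot b_j&=-\mathrm i(l_{j+1}d_j+a_jr^*_{j-1}),\\ \dot c_j&=\mathrm i(l^*_{j+1}a_j+d_jr_{j-1}),&\dot d_j&=\mathrm i(l^*_{j+1}b_j-c_jr^*_{j-1}).\end{aligned}$$
The equations for $a_j$ and $d_j$ make the following systems compatible:
$$h_{j+1}=a_jh_j,\quad\dot h_j=-\mathrm il_jr_{j-1}h_j,\qquad\tilde h_{j+1}=d_j\tilde h_j,\quad\dot{\tilde h}_j=\mathrm il_j^*r^*_{j-1}\tilde h_j.$$
Take $h_0(0)=1_p$ and $\tilde h_0(0)=1_q$. Differentiation shows that
$$\alpha_j=-\tilde h_{j+1}^{-1}c_jh_j,\qquad\beta_j=-h_{j+1}^{-1}b_j\tilde h_j$$
solve (1.2).

For scalars, $|h_j|=|\tilde h_j|$ and hence $\beta_j=\bar\alpha_j$. The twist is $\mathrm e^{\mathrm i\vartheta}=\prod_ja_j/d_j$. Up to a diagonal unitary gauge transformation, $g_jD$ is then the Szegő transfer matrix $\rho_j^{-1}\begin{pmatrix}z&-\bar\alpha_j\\-\alpha_jz&1\end{pmatrix}$.

## B Two estimates on polynomial maps

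The Remez inequality [26] states that a polynomial $f$ of degree at most $d$ on a real ball $B$ satisfies
$$\big|\{x\in B:|f(x)|\le\epsilon\sup\nolimits_B|f|\}\big|\le C\epsilon^{1/d}|B|,\tag{B.1}$$
with $C$ depending only on the dimension.

*Proof of Lemma 1.* Let $m=1$. Parametrize a neighbourhood of the identity in $G$ by $h=(1+Z)(1-Z)^{-1}$, with $Z$ in a small ball of $\mathfrak u(p,q)$. Then $F(h)\det(1-Z)^d$ is a polynomial of degree at most $nd$ in $Z$.

The complexification of $\mathfrak u(p,q)$ is the full matrix algebra. By Bernstein's growth estimate for polynomials, the supremum over the real ball is therefore at least $C^{-d}\|F\|$. By (B.1), the mean of $\log^-(|F(h)|/\|F\|)$ is at most $Cd$.

Apply this to $F(g\,\cdot)$, whose norm is at least $\|g\|^{-d}\|F\|$. The density of $\lambda_{P_0}$ changes by a bounded factor under $g\mapsto gh$. Integrating over $g$ gives
$$\int\log^-\big(|F|/\|F\|\big)\,\mathrm d\lambda_{P_0}\le Cd,$$
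and (A1) concludes. The group $U(n)$ is treated in the same way.

For general $m$, start from a maximizer of $|F|$ and replace its matrices by the random ones, one at a time. Each replacement costs at most $Cd$. ∎

**Lemma B.** *Let $z_1,\dots,z_m$ be distinct points with $0<|z_i|<1$. There is an $r_0$ such that the map*
$$(g_1,\dots,g_{r_0})\mapsto\big(g_{r_0}D(z_i)\cdots g_1D(z_i)\big)_{i=1}^m\in PGL_n(\mathbb C)^m$$
*is a submersion at some point, and sends every product of bounded, compactly supported densities to a bounded density.*

*Proof.* For a word $w$ in elements of $G$, let $T_w$ be its image. Let $V(w)\subset\mathfrak{sl}_n(\mathbb C)^m$ be the range of the differential, right translated to the identity. Then
$$V(ww')=V(w)+\mathrm{Ad}(T_w)V(w').$$
Choose $w$ so that $V=V(w)$ has maximal dimension. Then $\mathrm{Ad}(T_w)V(w')\subset V$ for all $w'$. Taking $w'=w$ gives $\mathrm{Ad}(T_w)V=V$, so $V$ contains every $V(w')$. From $V(w'w)\subset V$ we get $\mathrm{Ad}(T_{w'})V=V$.

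Thus $V$ is invariant under $D$ and $G$. It contains all $\mathrm{Ad}(D^j)\mathfrak u(p,q)$, modulo scalars, and is stable under brackets with them. Their real span contains the tuples
$$\begin{pmatrix}0&f(z_i)\\f(1/\bar z_i)^*&0\end{pmatrix}_{i=1,\dots,m}$$
for every matrix polynomial $f$. The $2m$ points $z_i,1/\bar z_i$ are distinct, so by interpolation all off-diagonal tuples occur. These generate $\mathfrak{sl}_n(\mathbb C)^m$, which proves the submersion property for words of this length and for all longer ones.

Since $G$ is connected and the map is analytic, it is a submersion on a dense open set. Such a map sends a bounded, compactly supported density to a density in $L^{1+\epsilon}$ for some $\epsilon>0$, see [21, Theorem 1.1] and [20, Section 2]. By Young's inequality on the unimodular group $PGL_n(\mathbb C)^m$, a convolution of sufficiently many such densities is bounded. Concatenating that many words gives $r_0$. ∎

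## References

[1] M. J. Ablowitz, B. Prinari, A. D. Trubatch, *Discrete and Continuous Nonlinear Schrödinger Systems*, Cambridge University Press, 2004.

[2] M. Cafasso, Matrix biorthogonal polynomials on the unit circle and non-Abelian Ablowitz-Ladik hierarchy, arXiv:0804.3572.

[3] T. Tsuchida, Integrable discretization of the vector/matrix nonlinear Schrödinger equation and the associated Yang-Baxter map, arXiv:1505.07924.

[4] H. Spohn, Hydrodynamic equations for the Ablowitz-Ladik discretization of the nonlinear Schrödinger equation, J. Math. Phys. 63, 033305 (2022).

[5] O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Phys. Rev. X 6, 041065 (2016).

[6] B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Phys. Rev. Lett. 117, 207201 (2016).

[7] T. Grava, G. Mazzuca, Commun. Math. Phys. 399, 1689 (2023).

[8] G. Mazzuca, R. Memin, Large deviations for Ablowitz-Ladik lattice, and the Schur flow, Electron. J. Probab. 28 (2023).

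[9] H. Spohn, Currents of the Ablowitz-Ladik chain, arXiv:2405.02707.

[10] C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, J. Stat. Phys. 31, 577 (1983).

[11] D. A. Croydon, M. Sasada, Commun. Math. Phys. 383, 427 (2021).

[12] A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.

[13] B. Doyon, H. Spohn, T. Yoshimura, A geometric viewpoint on generalized hydrodynamics, arXiv:1704.04409.

[14] F. Hübner, B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv:2411.04922.

[15] P. D. Lax, C. D. Levermore, Commun. Pure Appl. Math. 36, 253 (1983).

[16] W. Craig, B. Simon, Duke Math. J. 50, 551 (1983).

[17] A. Aggarwal, Asymptotic scattering relation for the Toda lattice, arXiv:2503.08018.

[18] M. Goldstein, W. Schlag, Ann. of Math. 154, 155 (2001).

[19] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Commun. Math. Phys. 118, 31 (1988).

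[20] F. Ricci, E. M. Stein, J. Funct. Anal. 78, 56 (1988).

[21] I. Glazer, Y. I. Hendel, S. Sodin, Integrability of pushforward measures by analytic maps, arXiv:2202.12446.

[22] I. Ya. Goldsheid, G. A. Margulis, Russian Math. Surveys 44(5), 11 (1989).

[23] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[24] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[25] B. Simon, *Orthogonal Polynomials on the Unit Circle, Part 1*, American Mathematical Society, 2005.

[26] Yu. A. Brudnyi, M. I. Ganzburg, Math. USSR Izv. 7, 345 (1973).
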